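# Windowed Decoding of Spatially Coupled Codes Is Universal for Channels with Memory and Multiple Users

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spatially coupled LDPC codes achieve the capacity of all binary memoryless symmetric channels at once. Numerical work dating from 2011 suggests that the same holds for intersymbol-interference channels, multiple-access channels and correlated sources. We prove this for an arbitrary joint distribution of the users' bits and the receiver's observation. One ensemble, which depends only on the rates and on a gap $\varepsilon$, decodes every set of users that satisfies the Slepian–Wolf inequalities with margin $\varepsilon$. A windowed decoder with a single iteration per window position suffices. With a suitable coupling profile, each bit takes part in $O(1/\varepsilon)$ iterations. On a finite-state channel the cost per bit is then $O(\frac1\varepsilon\ln\frac1\varepsilon)$, the order conjectured by Khandekar and McEliece. We also prove threshold saturation at fixed degrees in the same generality.

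**Keywords.** Low-density parity-check codes, spatial coupling, windowed decoding, channels with memory, multiple-access channels, universality.

## I. Introduction

Low-density parity-check (LDPC) codes under belief propagation (BP) can be tuned to perform very well on a given channel. Spatial coupling, which originates in the convolutional codes of Felström and Zigangirov [1], removes the need for tuning. Kudekar, Richardson and Urbanke proved that coupling lifts the BP threshold to the MAP threshold on the erasure channel [2]. They then showed that one coupled ensemble approaches the capacity of every binary memoryless symmetric (BMS) channel of a given capacity [3]. Kumar et al. gave a proof by potential functions [4].

The same behavior was soon observed on channels with memory [5], [6], on multiple-access channels [7], [8] and for correlated sources [9]. Universality is especially valuable there, since a transmitter rarely knows the impulse response or the gains of the other users. Proofs exist for erasure-type models, whose density evolution is finite-dimensional [10], [11]. Kasai recently treated coupled MacKay–Neal codes on symmetric Markov noise by a reduction to BMS channels [12]. For Gaussian intersymbol-interference (ISI) and multiple-access channels, a 2026 survey still describes the evidence as numerical [13]. Multistage decoding [14] and rate splitting [15] reach the same rates, but with component rates chosen for the channel.

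A second question concerns cost. Iyengar, Siegel, Urbanke and Wolf [16] showed that a sliding window retains the BP threshold on the erasure channel, up to a loss exponentially small in the window size. They allowed unlimited iterations in each window, and they left other channels open. Khandekar and McEliece [17] conjectured that iterative decoding at gap $\varepsilon$ to capacity costs order $\frac1\varepsilon\ln\frac1\varepsilon$ per bit. Sason and Wiechman [18] proved a lower bound of order $1/\varepsilon$ on the number of iterations for several ensembles on the erasure channel. Polar codes have lower complexity [19], but their standard construction depends on the channel.

Our main result, Theorem 8, proves universality for all of these problems together, under windowed decoding and at the conjectured cost. It assumes no symmetry or other structure of the channel law. Theorem 6 proves threshold saturation at fixed degrees in the same setting.

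The proof follows the decoder in the frame of the moving window. An entropy balance shows that the excess redundancy must appear as information reaching the newest section. When check degrees are large, this is possible only if some user is already nearly decoded a short distance behind. We remove that user and repeat. The argument never has to classify the fixed points of density evolution.

Several ingredients are borrowed. The potential function and moment expansions follow [4], [20]. Summation by parts along a traveling profile underlies the wave analyses in [11], [21]. Nonuniform coupling was proposed for faster decoding in [22], and coset symmetrization is from [23].

Section II introduces the codes and states the saturation theorem. Section III describes the windowed decoder and states the main result, which Section IV proves. Section V gives applications, and Section VI concludes.

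## II. Spatially Coupled Codes

The $(d,r,\omega,L)$ ensemble has variable degree $d\ge3$, redundancy $r\in(0,1]$ and chain length $L$. Its *coupling profile* is a probability vector $\omega=(\omega_0,\dots,\omega_{\gamma-1})$, and $\gamma$ is the *coupling length*.

Each section $i\in[L]$ holds $N$ variable nodes of degree $d$. Each position $b\in[L+\gamma-1]$ holds $rN$ checks, whose degrees are $\lfloor d/r\rfloor$ or $\lceil d/r\rceil$ with average $d/r$. At every section and every check position, the $dN$ sockets are split at random into groups of sizes $\omega_\ell dN$. Group $\ell$ of section $i$ is matched at random with group $\ell$ of position $i+\ell$. Unmatched check sockets are deleted. We ignore rounding, since $N\to\infty$ with all else fixed.

There are at most $r(1+\gamma/L)$ checks per bit. For uniform $\omega$ and integer $d/r$, this is the regular ensemble of [2], [16].

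Let $q$ be the check degree polynomial from the edge perspective, and let $D$ be an upper bound on the check degrees. Then

$$\int_0^1q=\frac rd,\qquad 1-D(1-t)\le q(t)\le t^{d-1}. \tag{1}$$

**Definition 1 (Source).** A *source* with $K$ users is a distribution $P$ of $(X^1,\dots,X^K,Y)$, where $X^j\in\{0,1\}^k$ and $Y$ is arbitrary. One such tuple is a *block*, and each section consists of $N/k$ blocks. We require the blocks to be *mixing* in the following sense. Any fixed number of blocks, drawn uniformly from prescribed sections, have a joint law that converges in total variation to the product of copies of $P$ as $N\to\infty$. □

Independent blocks are mixing. So are consecutive blocks of a stationary process that is finitely dependent, or is driven by an irreducible aperiodic finite Markov chain, or is totally ergodic with a finite alphabet.

User $j$ has its own independent graph from the $(d,r_j,\omega,L)$ ensemble, with polynomial $q_j$. The decoder knows $P$, the observations $Y$ and the syndrome of each user.

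Channel coding is a special case. Let each user send a uniformly chosen word from a random coset known to the receiver. The inputs are then independent and uniform, and the coset plays the role of the syndrome.

### A. Message Densities

We describe a BMS channel by the law $x$ of its log-likelihood ratio (LLR) $\lambda$ given input $0$, and call $x$ a *density*. The useless and perfect channels are $\Delta_0$ and $\Delta_\infty$. The variable and check operations are $\circledast$ and $\boxtimes$. We write $x\preceq x'$ when $x$ is degraded with respect to $x'$. Put

$$\mu_n(x)=\mathbb E\tanh^{2n}(\lambda/2),\qquad w_n=\frac1{2n(2n-1)\ln2},\qquad \langle x,y\rangle=\sum_{n\ge1}w_n\mu_n(x)\mu_n(y).$$

The weights sum to one, and the pairing extends bilinearly to differences of densities. Let $m=1-\mu_1$. Write $H$, $B$ and $P_e$ for the entropy, Bhattacharyya parameter and error probability of a density. We use the following standard facts [4, Sec. II], [24, Ch. 4].

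* We have $\mu_n(x\boxtimes y)=\mu_n(x)\mu_n(y)$ and $H(x)=1-\sum_nw_n\mu_n(x)$. By the duality rule, $H(x\circledast y)=\langle\Delta_\infty-x,\Delta_\infty-y\rangle$.
* Mixtures, $\circledast$ and $\boxtimes$ preserve $\preceq$, and each $\mu_n$ is nondecreasing in this order. If $P_e(x)\le\eta\le\frac12$, then $x\succeq\mathrm{BSC}(\eta)$.
* We have $2P_e\le m\le B\le\sqrt m$ and $H\le B$. Also $B(x\circledast y)=B(x)B(y)$, $B(x\boxtimes y)\le B(x)+B(y)$ and $m(x\circledast y)\ge m(x)m(y)$.
* The space of densities is compact, both operations are continuous, monotone sequences converge, and limits preserve $\preceq$.

Let a bit $Z$ have any prior, and let $\lambda$ be its posterior LLR given some observation. Given $|\lambda|$, the sign of $\lambda$ is correct with probability $1/(1+e^{-|\lambda|})$. Thus the law of $(-1)^Z\lambda$ is a density, which we call the density of $Z$ given that observation. Its entropy is the conditional entropy of $Z$. By Jensen's inequality, it improves when the observation is enlarged.

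**Definition 2 (Detector).** Let $\underline y=(y^1,\dots,y^K)$ be densities. Give each bit of $X^j$ in a block $d$ independent side observations through $y^j$. Let $\Psi(\underline y)$ be $1/k$ times the entropy of $X=(X^1,\dots,X^K)$ given $Y$ and all side observations.

Let $G^j(\underline y)$ be the density of a bit of user $j$ given $Y$ and the side observations of all *other* bits, averaged over the $k$ bits. Set

$$F^j(\underline y)=G^j(\underline y)\circledast(y^j)^{\circledast(d-1)}.\qquad\square$$

For every source,

$$B(F^j(\underline y))\le B(y^j)^{d-1}\le m(y^j)^{(d-1)/2}\le e^{-(d-1)\mu_1(y^j)/2}. \tag{2}$$

**Lemma 3 (Detector Inequality).** The maps $G^j$ and $F^j$ are monotone and continuous. If $\underline y\preceq\underline y'$, then

$$d\sum_j\langle\Delta_\infty-F^j(\underline y'),\,y'^j-y^j\rangle\le\Psi(\underline y)-\Psi(\underline y')\le d\sum_j\langle\Delta_\infty-F^j(\underline y),\,y'^j-y^j\rangle. \tag{3}$$

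### B. BP Performance

All messages start at LLR zero. An iteration on a set of sections has three steps.

1. The adjacent checks recompute their messages, using their syndrome bits.
2. In each block, the detector computes the extrinsic posterior LLR of every bit, using the sums of check messages as side information.
3. Each variable sends on each edge the detector's LLR plus the messages from its other checks.

The *BP decoder* updates all sections in every iteration.

**Lemma 4 (Density Evolution).** Fix finitely many iterations and let $N\to\infty$. The densities of the variable messages evolve as follows. Initially $x_i^j=\Delta_0$ for $i\in[L]$, and always $x_i^j=\Delta_\infty$ for $i\notin[L]$. An update of section $i$ performs

$$\bar x_b^j=\sum_\ell\omega_\ell x_{b-\ell}^j,\qquad z_b^j=q_j(\bar x_b^j),\qquad y_i^j=\sum_\ell\omega_\ell z_{i+\ell}^j,\qquad x_i^j\leftarrow F^j(\underline y_i), \tag{4}$$

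where $q_j$ is evaluated with $\boxtimes$-powers. The bit error probability of user $j$ in that section tends to $P_e(F^j(\underline y_i)\circledast y_i^j)$.

Both lemmas are proved in Appendix I. All error probabilities below refer to this limit.

**Definition 5 (Potential and Energy Gap).** For densities $\underline x=(x^1,\dots,x^K)$, let $y^j=q_j(x^j)$ and

$$V_j(x)=d\sum_nw_n\int_{\mu_n(x)}^1\big(q_j(t)-q_j(\mu_n(x))\big)\,dt,\qquad U(\underline x)=\sum_jV_j(x^j)-\Psi(\underline y).$$

Call $\underline x$ a *fixed point* if $x^j=F^j(\underline y)$ for all $j$. The *energy gap* $\mathcal E$ is the infimum of $U$ over fixed points other than $(\Delta_\infty,\dots,\Delta_\infty)$. □

For one user on a BMS channel, $U$ is the potential of [4].

**Theorem 6 (Threshold Saturation).** Let $\omega$ be uniform, and let the source and degrees be arbitrary.

(a) If $\mathcal E>0$ and $\gamma>2Kd/\mathcal E$, then for every $L$ the bit error probability of BP tends to zero with the number of iterations.

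(b) If $\mathcal E<0$, then at every iteration the posterior bit entropy of BP, summed over users and averaged over sections, is at least $|\mathcal E|-3K\gamma/L$.

(c) Suppose that $\mathcal E<0$, the blocks are independent and every $d/r_j$ is an even integer. In the uncoupled ensemble ($\gamma=L=1$), the entropy of all bits given the observations, graphs and syndromes is at least $(|\mathcal E|-o(1))N$.

The proof is in Appendix III. Parts (a) and (b) identify the coupled BP threshold. For even check degrees, part (c) shows that coupled BP succeeds whenever uncoupled MAP decoding does, apart from the borderline case $\mathcal E=0$.

## III. Windowed Decoding

The *windowed decoder* (WD) of size $W$ performs iterations $t=1,\dots,L+W-1$. Iteration $t$ updates the sections of the chain in $\{t-W+1,\dots,t\}$, for all users. The window therefore advances after every iteration.

Messages are retained as the window moves. A section is decided at its last update, and its soft messages remain available to its neighbors.

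### A. Complexity and Latency

Each bit is updated $W$ times, and each block requires $W$ calls of the detector. If $W\ge\gamma$ and the $r_j$ are bounded away from zero, the graph contributes $O(dW)$ operations on LLRs per bit. On a finite-state channel the detector is the BCJR algorithm, whose cost per bit depends only on the trellis. The latency is at most $W+\gamma$ sections, whatever the chain length.

### B. Asymptotic Performance

**Definition 7 (Decodable Set).** A set $S$ of users is *$\varepsilon$-decodable* if, for every nonempty $T\subseteq S$,

$$\frac1kH(X^T\mid X^{S\setminus T},Y)\le\sum_{j\in T}r_j-\varepsilon.\qquad\square \tag{5}$$

When $S$ contains all users, these are the Slepian–Wolf inequalities with margin $\varepsilon$.

Besides the uniform profile, we use the *graded profile*

$$\omega_\ell=\frac1d\Big[\Lambda\Big(\frac{\ell+1}\gamma\Big)-\Lambda\Big(\frac\ell\gamma\Big)\Big],\qquad \Lambda(s)=(1-cs)^{-5}-1,\qquad c=1-(1+d)^{-1/5}. \tag{6}$$

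Here $\Lambda(0)=0$ and $\Lambda(1)=d$, and $\omega_\ell$ increases with $\ell$.

**Theorem 8 (Universality of WD).** Fix $K$ and $r_0\in(0,1)$. There are constants $A$ and $\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$, let $r_1,\dots,r_K\in[r_0,1]$, and let

$$A\ln\tfrac1\varepsilon\le d\le2A\ln\tfrac1\varepsilon.$$

Use either the uniform profile with $\gamma=\lceil Ad/\varepsilon\rceil$ or the graded profile with $\gamma=\lceil A/\varepsilon\rceil$. Let $W=(5K+p)\gamma$ for an integer $p\ge0$.

Then, for every $L$, every $k$, every source $P$ and every $\varepsilon$-decodable set $S$, the WD attains bit error probability at most $\varepsilon^{2^p}$ in every section of every user in $S$.

*Discussion:* The codes and the window do not depend on $P$, on $k$ or on $S$. The decoder needs $P$, but it is not told which users are decodable or in what order to decode them.

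Taking $L\ge\gamma/\varepsilon$ costs at most $\varepsilon$ in rate. For fixed $p$, the graded profile gives $W=O(1/\varepsilon)$ and $dW=O(\frac1\varepsilon\ln\frac1\varepsilon)$. The uniform profile costs one more logarithmic factor. As in [16], a smaller target error probability $\delta$ adds $O(\gamma\ln\ln\frac1\delta)$ sections to the window. □

## IV. Performance Analysis

We first replace the decoder by a constellation that is stationary in the moving frame. We then derive an entropy balance for this constellation. The balance yields one decoded user, and induction yields the others.

### A. The Moving Frame

Just before iteration $t$, section $i$ has *age* $a=t-i$. The window consists of the ages $0,\dots,W-1$. For a constellation $(\underline x_a)_{a\in\mathbb Z}$ indexed by age, the quantities in (4) become

$$\bar x_b=\sum_\ell\omega_\ell x_{b+\ell},\qquad z_b=q(\bar x_b),\qquad y_a=\sum_\ell\omega_\ell z_{a-\ell}.$$

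We omit the user index when one user is under discussion. Put $g_a^j=G^j(\underline y_a)$ and $f_a^j=F^j(\underline y_a)$. If $\underline x_a$ is nondecreasing in $a$, so are all these sequences.

**Definition 9 (Stationary Constellation).** Fix a density $x_*$. The *stationary constellation* of size $W$ is the least solution of

$$x_a^j=\begin{cases}\Delta_0,&a\le0,\\ f_{a-1}^j\boxtimes x_*,&1\le a\le W,\\ x_*,&a>W.\end{cases} \tag{7}$$

To construct it, start with $\Delta_0$ at ages $1,\dots,W$ and iterate (7). The iterates increase, and each is nondecreasing in $a$. By continuity their limit solves (7). □

The density $x_*$ stands for the sections that have left the window. The next lemma says when this boundary condition is justified.

**Lemma 10 (Comparison with the Decoder).** Suppose $f_{W-1}^j\succeq x_*$ for every user. Then, for a WD of any size at least $W$, a section of age $a$ always sends densities at least as good as $\underline x_a$.

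*Proof:* Before the first iteration, the sections of positive age lie outside the chain and are perfect. Assume the claim before some iteration. A section updated at age $a$ then sends a density at least as good as $f_a$.

For $0\le a<W$ we have $f_a\succeq x_{a+1}$. For $a\ge W-1$ we have $f_a\succeq x_*$. A section that has left the window keeps its last density, which is therefore at least as good as $x_*$. ∎

**Lemma 11 (Restart).** Let $\underline x$ be the stationary constellation of size $W$ for a source $P$, and let $0\le s<W$. Let $P'$ be a source whose users form a subset $T$ of those of $P$, with the same ensembles. Let $\underline x'$ be its stationary constellation of size $W-s$.

Suppose that, for all $a\ge s$ and $j\in T$, the detector of $P'$ satisfies $G'^j(\underline v)\preceq g_a^j$ whenever $v^i\preceq y_a^i$ for all $i\in T$. Then $x_a'^j\preceq x_{a+s}^j$ and $y_a'^j\preceq y_{a+s}^j$ for all $a$ and all $j\in T$.

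*Proof:* The inequality for $x'$ holds at the start of the iteration that defines $\underline x'$, and it implies the one for $y'$. By the hypothesis, each step of (7) preserves it. Now pass to the limit. ∎

### B. Entropy Balance

We state the balance slightly more generally, for use in Theorem 6. Consider a nondecreasing constellation with limit $\underline x_-$ as $a\to-\infty$, and with limit $x_*$ for every user as $a\to+\infty$. Suppose that $x_a^j=f_{a-1}^j\boxtimes x_*$ on an interval $J$ of ages, and that $x_a^j=x_*$ above $J$. Define the *lag* of user $j$ by

$$E^j=d\sum_{a\in J}\langle f_{a+1}^j-f_{a-1}^j,\;y_{a+1}^j-y_a^j\rangle.$$

**Proposition 12 (Entropy Balance).** We have

$$U(\underline x_-)\le\sum_j\big(d\,\Gamma^j+dH(x_*)+E^j\big),$$

where $\Gamma^j=\mu_1(y_s^j)$ if $J$ has least element $s$, and $\Gamma^j=0$ if $J$ is unbounded below.

*Proof:* Fix a user and write $\partial y_a=y_{a+1}-y_a$. All series below have nonnegative terms. Moving the average over $\ell$ from one factor to the other gives

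$$\sum_a\langle x_{a+1}-x_a,y_{a+1}\rangle=\sum_b\langle\bar x_{b+1}-\bar x_b,z_{b+1}\rangle.$$

For each moment, the right side is an upper Riemann sum for the increasing function $q$. Since $q\le1$, it is at least

$$\sum_nw_n\int_{\mu_n(x_-)}^{\mu_n(x_*)}q\ \ge\ \sum_nw_n\int_{\mu_n(x_-)}^1q-H(x_*).$$

Summation by parts shows that the left side equals

$$\langle x_*-x_-,q(x_-)\rangle+\sum_a\langle x_*-x_a,\partial y_a\rangle.$$

The first term only increases when $x_*$ is replaced by $\Delta_\infty$. Hence

$$V(x_-)\le dH(x_*)+d\sum_a\langle x_*-x_a,\partial y_a\rangle. \tag{8}$$

In the last sum, the terms above $J$ vanish. If $J$ has least element $s$, the terms below $J$ total at most $\langle\Delta_\infty,y_s\rangle\le\mu_1(y_s)$. For $a\in J$,

$$\mu_n(x_*-x_a)=\mu_n(x_*)\big(1-\mu_n(f_{a-1})\big)\le\big(1-\mu_n(f_{a+1})\big)+\mu_n(f_{a+1}-f_{a-1}).$$

The second term on the right contributes $E^j$ to (8). Summed over users, the first contributes

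$$\sum_{a\in J}d\sum_j\langle\Delta_\infty-f_{a+1}^j,\partial y_a^j\rangle\le\sum_{a\in J}\big(\Psi(\underline y_a)-\Psi(\underline y_{a+1})\big),$$

by (3). This telescopes to at most $\Psi(\underline y_{-\infty})$. Summing (8) over users proves the claim. ∎

**Lemma 13 (Bound on the Lag).** For the uniform profile, $E^j\le2d/\gamma$. For the graded profile with $\gamma\ge2(1+d)^{1/5}$, we have $E^j\le C/\gamma$, where $C$ is an absolute constant.

The proof is in Appendix II. Neither bound depends on the source.

### C. The First User

From now on we use the parameters of Theorem 8. Set

$$D=\lceil d/r_0\rceil,\qquad \eta=D^{-(d-1)/2},\qquad x_*=\mathrm{BSC}(\eta).$$

Let $h_2$ be the binary entropy function. Choose $A\ge6$ so large that $h_2(3/A)\le r_0/2$ and Lemma 13 gives $E^j\le\varepsilon/(8K)$.

As $\varepsilon\to0$, $\eta$ decays faster than every power of $\varepsilon$. Also $\max_\ell\omega_\ell=O(d^{1/5}/\gamma)$ for both profiles. We take $\varepsilon_0$ small enough for the numerical inequalities below, and in particular so that $Kd\,h_2(\eta)\le\varepsilon/8$.

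For a stationary constellation we have $x_-^j=\Delta_0$ and $J=\{1,\dots,W\}$. By (1), $V_j(\Delta_0)=r_j$. Thus Proposition 12 gives, for every source with at most $K$ users,

$$\sum_jr_j-\frac1kH(X\mid Y)\le d\sum_j\mu_1(y_1^j)+\frac\varepsilon4. \tag{9}$$

Excess redundancy therefore forces informative check messages at the leading edge of the window.

Such messages in turn force reliable variables. Indeed, $y_a\preceq z_a$ and $\bar x_a\preceq x_{a+\gamma-1}$, while (1) gives $\mu_1(z_a)\le e^{-(d-1)m(\bar x_a)}$. Hence

$$\mu_1(y_a)\ge\alpha\quad\Longrightarrow\quad m(x_{a+\gamma-1})\le\frac{\ln(1/\alpha)}{d-1}. \tag{10}$$

Say that a user is *decoded from age $s$* if $m(y_a)\le1/D$ for all $a\ge s$. By (2), this implies

$$f_a\succeq x_*\quad\text{and}\quad y_a^{\circledast d}\succeq x_*\qquad(a\ge s). \tag{11}$$

**Lemma 14 (Completion).** Let $W\ge5\gamma$. A user with $\mu_1(y_{\gamma+1})\ge d^{-2}$ is decoded from age $4\gamma$.

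*Proof:* By (10), $m(x_a)\le\sigma:=2\ln d/(d-1)$ for all $a\ge2\gamma$. We show by downward induction that

$$m(x_a)\le D^{-2}\qquad(a>3\gamma). \tag{12}$$

This holds for $a>W$, because $m(x_*)\le4\eta\le D^{-2}/2$. Let $3\gamma\le a<W$, and assume (12) at all ages at least $a+2$.

Write $\Omega_\ell=\sum_{i\le\ell}\omega_i$. All ages in the average $\bar x_{a-\ell}$ exceed $2\gamma$, and those below $a+2$ have total weight $\Omega_{\ell+1}$. Therefore

$$m(\bar x_{a-\ell})\le D^{-2}+\sigma\Omega_{\ell+1}.$$

Put $\xi=1/(4\sigma D)$, which is of order $1/\ln d$. If $\Omega_{\ell+1}\le\xi$, then (1) gives $\mu_1(z_{a-\ell})\ge1/2$. These offsets have total weight at least $\xi-2\max_\ell\omega_\ell\ge\xi/2$. Thus $\mu_1(y_a)\ge\xi/4$, and (2) gives

$$m(x_{a+1})\le m(f_a)+m(x_*)\le e^{-(d-1)\xi/8}+D^{-2}/2\le D^{-2}.$$

This proves (12). For $a\ge4\gamma$, the density $y_a$ involves only ages above $3\gamma$. So (1) gives $m(y_a)\le1/D$. ∎

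**Proposition 15 (One User Is Decoded).** Consider a source with at most $K$ users such that $\frac1kH(X\mid Y)\le\sum_jr_j-\varepsilon/2$. If $W\ge5\gamma$, some user is decoded from age $4\gamma$.

*Proof:* By (9), some user has $\mu_1(y_1)\ge\varepsilon/(4Kd)\ge\varepsilon^2$. Fix that user. By (10),

$$m(x_\gamma)\le\frac{2\ln(1/\varepsilon)}{d-1}\le\frac3A.$$

If $\mu_1(y_\gamma)\ge1/(2d)$, Lemma 14 applies. Otherwise the reliability must come from the detector, since

$$m(x_\gamma)\ge m(f_{\gamma-1})\ge m(g_{\gamma-1})\,m(y_{\gamma-1})^{d-1}\ge\tfrac12m(g_{\gamma-1}).$$

It follows that $P_e(g_{\gamma-1})\le3/A$. Hence $g_a\succeq\mathrm{BSC}(3/A)$ for all $a\ge\gamma$.

Let $P'$ be the one-user source consisting of a uniform bit observed through $\mathrm{BSC}(3/A)$. Lemma 11 applies with $s=\gamma$. For $P'$, the left side of (9) is at least $r_0/2$. Therefore

$$\mu_1(y_{\gamma+1})\ge\mu_1(y_1')\ge\frac{r_0}{4d}\ge d^{-2},$$

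and Lemma 14 applies in this case too. ∎

### D. The Remaining Users

**Proposition 16 (All Users Are Decoded).** Let a source have $K'\le K$ users, and let the set of all its users be $(\varepsilon-(K-K')h_2(\eta))$-decodable. If $W\ge5K'\gamma$, every user is decoded from age $(5K'-1)\gamma$.

*Proof:* We use induction on $K'$. The margin is at least $\varepsilon/2$, so Proposition 15 gives a user $j$ decoded from age $4\gamma$. This settles the case $K'=1$.

For $K'>1$, let $Z$ be an observation of $X^j$ through $\mathrm{BSC}(\eta)$. Define $P'$ by removing user $j$ and replacing $Y$ with $(Y,Z)$. By (11), the side information on user $j$ at ages $a\ge5\gamma$ is at least as good as $Z$. So Lemma 11 applies with $s=5\gamma$.

Let $T$ be a nonempty set of remaining users, and let $T'$ consist of the other remaining users. Then

$$H(X^T\mid X^{T'},Y,Z)\le H(X^T\mid X^{T'},X^j,Y)+H(X^j\mid Z),$$

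and $H(X^j\mid Z)\le kh_2(\eta)$. Thus $P'$ satisfies the hypothesis with $K'-1$ users. By induction, its users are decoded from age $(5K'-6)\gamma$. Lemma 11 transfers this to the original constellation at age $(5K'-1)\gamma$. ∎

*Proof of Theorem 8:* Replacing the side information on users outside $S$ by $\Delta_0$ can only degrade the decoder. The resulting recursion is that of the marginal source $(X^S,Y)$.

Apply Proposition 16 to this source with size $5K\gamma$. By (11), the hypothesis of Lemma 10 holds. Hence the actual messages of users in $S$ at ages at least $5K\gamma$ satisfy $m\le4\eta\le\min(\varepsilon,D^{-2})$.

Suppose that a user's messages at ages at least $s$ always satisfy $m\le\beta\le D^{-2}$, and that $s+\gamma\le W$. By (1) and (2), its messages at ages at least $s+\gamma$ satisfy

$$m\le(D\beta)^{(d-1)/2}\le\beta^2,$$

since $d\ge9$. Applying this $p$ times gives $m\le\varepsilon^{2^p}$ at age $W$. The final decision is at least as reliable as the last outgoing message. ∎

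## V. Applications

Consider first a binary-input channel whose input–output process is stationary under independent uniform inputs, with blocks of every length mixing. Its *symmetric information rate* is

$$I=1-\lim_{k\to\infty}\frac1kH(X_1^k\mid Y_1^k).$$

The limit exists by subadditivity. This class includes ISI channels with a finite impulse response and Gaussian noise, and ergodic Gilbert–Elliott channels.

**Corollary 17 (Channels with Memory).** For $0<R<1$ and small $\varepsilon$, there is one coset ensemble of rate at least $R-\varepsilon$ with the following property. A WD of size $O(1/\varepsilon)$ attains bit error probability at most $\varepsilon$ on every such channel with $I>R+\varepsilon$. On a finite-state channel it uses $O(\frac1\varepsilon\ln\frac1\varepsilon)$ operations per bit.

*Proof:* Apply Theorem 8 with $K=1$, $r=1-R$, the graded profile and $L\ge\gamma/\varepsilon$. The receiver chooses $k$ so that $\frac1kH(X_1^k\mid Y_1^k)\le r-\varepsilon$. ∎

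For rational $R$, one can choose $d$ so that $d/r$ is an integer. The uniform case of Theorem 8 then gives universality of the standard regular ensemble, with a window of size $O(\frac1\varepsilon\ln\frac1\varepsilon)$.

**Corollary 18 (Multiple Access).** Fix rates $R_1,\dots,R_K\in(0,1)$ and small $\varepsilon$. There are coset ensembles of rates at least $R_j-\varepsilon$ with the following property. On every memoryless binary-input $K$-user channel, the WD attains bit error probability at most $\varepsilon$ for each user of any set $S$ such that, under independent uniform inputs,

$$\sum_{j\in T}R_j\le I(X^T;Y\mid X^{S\setminus T})-\varepsilon\qquad\text{for all nonempty }T\subseteq S.$$

*Proof:* With $k=1$ and $r_j=1-R_j$, this condition is (5). ∎

In particular, the same codes approach every point of the uniform-input region of the Gaussian multiple-access channel, for all channel gains, without time sharing or rate splitting. Taking larger $k$ covers multiple-access channels with memory.

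Nonuniform inputs are handled in the usual way, by mapping several uniform bits to each symbol and treating the map as part of the channel. Since the codes do not depend on the channel, they also serve several receivers at once. This yields the Han–Kobayashi region [25], in which each of two receivers decodes three of four virtual users.

Finally, Theorem 8 applies directly to distributed compression. One set of syndrome encoders works for every totally ergodic finite-alphabet source whose entropy rates satisfy the Slepian–Wolf inequalities with margin greater than $\varepsilon$.

## VI. Conclusions

We showed that the universality of spatially coupled codes requires neither a memoryless channel, nor symmetry, nor a single user. The source enters the analysis through the monotonicity and continuity of its detector and through the entropy inequality (3). The windowed decoder needs one iteration per position, and graded coupling brings its cost to the order conjectured in [17].

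The results concern bit error probability as the section size tends to infinity, with the same known source law in every section. Finite-length guarantees and channels that change along the chain remain to be studied. At fixed even check degrees we proved that the coupled BP threshold is at least the uncoupled MAP threshold. We have not proved the reverse inequality.

## Appendix I: Proofs of Lemmas 3 and 4

*Proof of Lemma 3:* Monotonicity follows from data processing.

For continuity, represent each side observation by $\tau=\tanh(\lambda/2)$. Relative to its law under a uniform bit, its likelihood given the bit $Z$ is $1+(-1)^Z\tau$. Let $a_0$ and $a_1$ be the unnormalized posterior weights of a target bit. Given $Y$, they are nonnegative polynomials in the $\tau$'s, with bounded coefficients.

The expectation of a continuous function $\phi$ of the absolute posterior bias is the average of

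$$(a_0+a_1)\,\phi\Big(\frac{|a_0-a_1|}{a_0+a_1}\Big).$$

This function is bounded and continuous in the $\tau$'s, so its average is continuous in $\underline y$.

For (3), single out one side observation $O$ of a bit $Z$. Let $O'$ denote all other observations, including $Y$. Then

$$H(X\mid O,O')=H(Z\mid O,O')+H(X\mid Z,O').$$

The second term does not depend on the channel of $O$. If $g$ is the density of $Z$ given $O'$, the first term is $H(g\circledast y^j)$. Upgrading $O$ from $y^j$ to $y'^j$ therefore lowers the entropy by $\langle\Delta_\infty-g,y'^j-y^j\rangle$.

Upgrade the $Kkd$ side observations one at a time. At each step, $g$ lies between its values under $\underline y$ and under $\underline y'$. Averaged over the bits of user $j$, those two values are $F^j(\underline y)$ and $F^j(\underline y')$. Summing and dividing by $k$ gives (3). ∎

*Proof of Lemma 4:* Treat each block as one node. The relevant neighborhood of a random bit has bounded size, and it is a tree with probability tending to one. Its edge offsets converge to independent samples from $\omega$. Its blocks are sampled uniformly from their sections, independently of the source. By mixing, we may take them to be independent with law $P$.

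Multiply every message by $(-1)^Z$, where $Z$ is the true bit on its edge. This cancels the syndrome signs in the check rule. A check's signed output then depends only on other blocks, and its density is the $\boxtimes$-product of the input densities. It therefore acts as an independent BMS observation of the receiving bit. A deleted socket acts as a perfect input.

By induction on the iterations, the detector operates exactly as in Definition 2. Averaging over offsets, check degrees and bit positions gives (4) and the stated error probability. ∎

## Appendix II: Proof of Lemma 13

Fix a user. Put $\rho_b=\mu_1(z_b)$, $H_a=H(f_a)$ and $\omega_{-1}=0$. We have

$$y_{a+1}-y_a=\sum_{\ell=0}^{\gamma-1}(\omega_\ell-\omega_{\ell-1})z_{a+1-\ell}-\omega_{\gamma-1}z_{a+1-\gamma}.$$

Both profiles are nondecreasing, and $0\le\mu_n(z_b)\le\rho_b$. Hence

$$E\le\sum_{\ell=0}^{\gamma-1}d(\omega_\ell-\omega_{\ell-1})I_\ell,\qquad I_\ell=\sum_{a\in J}\rho_{a+1-\ell}(H_{a-1}-H_{a+1}). \tag{13}$$

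Since $H_a$ is nonincreasing, $I_\ell\le2$. For the uniform profile only $\ell=0$ contributes, which gives $E\le2d/\gamma$.

For the graded profile, fix $\ell\ge2$ and $a\in J$. Let

$$\rho=\rho_{a+1-\ell},\qquad \kappa=d(\omega_0+\dots+\omega_{\ell-2})=\Lambda\Big(\frac{\ell-1}\gamma\Big).$$

We bound $\rho$ in two ways.

First, every term of $y_{a-1}$ with offset at most $\ell-2$ is at least as good as $z_{a+1-\ell}$. Thus $\mu_1(y_{a-1})\ge\kappa\rho/d$, and (2) gives $H_{a-1}\le e^{-\kappa\rho/4}$.

Second, every term of $\bar x_{a+1-\ell}$ with offset at most $\ell-2$ is degraded with respect to $x_a$. Also $m(x_a)\ge m(f_{a-1})\ge H_{a-1}^2$. Thus (1) gives $\rho\le e^{-\kappa H_{a-1}^2/2}$.

Together these say that $\rho\le\varphi(H_{a-1})$, where

$$\varphi(h)=\min\Big\{\frac4\kappa\ln\frac1h,\ e^{-\kappa h^2/2}\Big\}.$$

The function $\varphi$ is decreasing, so $I_\ell\le2\int_0^1\varphi$. For $\kappa\ge1$, splitting the integral at $\kappa^{-1/3}$ gives

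$$\int_0^1\varphi\le4\kappa^{-4/3}\big(1+\tfrac13\ln\kappa\big)+e^{-\kappa^{1/3}/2}.$$

Combining this with $I_\ell\le2$, we obtain for every $\ell\ge1$

$$I_\ell\le C_1\Big(1+\Lambda\Big(\frac{\ell-1}\gamma\Big)\Big)^{-5/4}=C_1\Big(1-c\,\frac{\ell-1}\gamma\Big)^{25/4}.$$

Here and below the $C_i$ are absolute constants.

By (6), $d\omega_0\le C_2/\gamma$. For $1\le\ell<\gamma$,

$$d(\omega_\ell-\omega_{\ell-1})\le\gamma^{-2}\Lambda''\Big(\frac{\ell+1}\gamma\Big)\le\frac{30\cdot2^7}{\gamma^2}\Big(1-c\,\frac{\ell-1}\gamma\Big)^{-7}.$$

The last step uses $1-c\ge2/\gamma$. Substitution in (13) yields

$$E\le\frac{2C_2}\gamma+\frac{C_3}{\gamma^2}\sum_{\ell=1}^{\gamma-1}\Big(1-\frac{\ell-1}\gamma\Big)^{-3/4}\le\frac C\gamma.\qquad∎$$

## Appendix III: Proof of Theorem 6

**Part (a).** Consider the stationary constellations of size $W$ with $x_*=\Delta_\infty$. Let $\beta=1/(2D^2)$. The Bhattacharyya inequalities give

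$$B(x_{a+\gamma}^j)\le\big(D\,B(x_a^j)\big)^{d-1}\le\tfrac12B(x_a^j)\qquad\text{whenever }B(x_a^j)\le\beta. \tag{14}$$

Let $a_W\le W+1$ be the least age at which $B\le\beta$ for every user.

Suppose that $a_W\to\infty$ along a subsequence. Shift each constellation by $a_W$, and pass to a further subsequence along which all entries converge and $W-a_W$ has a limit, possibly infinite. The limiting constellation is nondecreasing. By (14), it tends to $\Delta_\infty$ at large ages. It satisfies $x_a=f_{a-1}$ on an interval unbounded below, and it is perfect above that interval.

By continuity, its limit $\underline x_-$ at $-\infty$ is a fixed point. This fixed point is not perfect, because some user has $B\ge\beta$ at age $-1$. Proposition 12 and Lemma 13 now give

$$\mathcal E\le U(\underline x_-)\le2Kd/\gamma,$$

which is a contradiction.

Thus $a_W$ is bounded. Let $W\to\infty$ along a subsequence, without shifting. The limit satisfies $x_a=\Delta_0$ for $a\le0$ and $x_a=f_{a-1}$ for all $a\ge1$. By (14), it tends to $\Delta_\infty$. The induction of Lemma 10 shows that, after $t$ iterations of BP, section $i$ is at least as good as $\underline x_{t+1-i}$. This proves (a).

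**Part (b).** We use the descent argument of [4]. Let $\underline x^0$ be a fixed point. Start (4) from $\underline x^0$ in every section. The iterates improve monotonically, and they dominate those of the actual decoder. Define

$$\mathcal U=\sum_{b=1}^{L+\gamma-1}\sum_jV_j(\bar x_b^j)-\sum_{i=1}^L\Psi(\underline y_i).$$

Let primes denote the next iterate. Integration by parts gives

$$V_j(x)=d\sum_nw_n\int_{\mu_n(x)}^1(1-t)\,dq_j(t).$$

Therefore the first sum in $\mathcal U$ decreases by at least

$$d\sum_{b,j}\langle\Delta_\infty-\bar x_b'^j,\,z_b'^j-z_b^j\rangle=d\sum_{i,j}\langle\Delta_\infty-x_i'^j,\,y_i'^j-y_i^j\rangle.$$

Since $x_i'^j=F^j(\underline y_i)$, the upper bound in (3) shows that $\sum_i\Psi(\underline y_i)$ decreases by at most this amount. So $\mathcal U$ is nonincreasing.

Initially all but at most $2\gamma$ sections see the fixed-point densities. Using $0\le V_j\le1$ and $0\le\Psi\le K$, we find $\mathcal U\le L\,U(\underline x^0)+3K\gamma$. Thus at every iteration

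$$\frac1L\sum_i\Psi(\underline y_i)\ge-U(\underline x^0)-\frac{3K\gamma}L.$$

By subadditivity of entropy, $\Psi$ is at most the sum of the users' average posterior bit entropies. Letting $U(\underline x^0)$ tend to $\mathcal E$ proves (b).

**Part (c).** We adapt the interpolation of [20]. Fix densities $\underline x$ and a number $\delta\in(0,1)$. Write $d_j=d/r_j$ and $y^j=q_j(x^j)$.

At time $t\in[0,1]$, give user $j$ a Poisson number of checks with mean $t(1-\delta)dN/d_j$. Also give it an independent Poisson number of side observations through $y^j$, with mean $(1-t)(1-\delta)dN$. Attach them to distinct, uniformly chosen variable sockets. Except with exponentially small probability, at least $\delta dN/2$ sockets of each user remain free. The exceptional event contributes $o(N)$ below, however the model is defined on it.

Let $h(t)$ be the expected conditional entropy of all bits. Draw $2n$ independent samples from the posterior. Let $Q_n\in[-1,1]$ be the average, over the free sockets of user $j$, of the product of their $2n$ signs at that socket.

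Adding one check lowers the entropy by the entropy of its parity. On average this is

$$\sum_nw_n\mathbb E(1-Q_n^{d_j})+o(1),$$

where the error accounts for sampling without replacement. Adding one side observation lowers it on average by

$$\sum_nw_n\,\mu_n(x^j)^{d_j-1}\,\mathbb E(1-Q_n).$$

For even $d_j$ and $u\in[0,1]$, concavity in $Q$ gives

$$\frac{1-Q^{d_j}}{d_j}-u^{d_j-1}(1-Q)\le\frac{1-u^{d_j}}{d_j}-u^{d_j-1}(1-u)=\int_u^1\big(q_j(s)-q_j(u)\big)\,ds.$$

Differentiating the Poisson averages and taking $u=\mu_n(x^j)$ yields

$$h'(t)\ge-N\sum_jV_j(x^j)-o(N).$$

At $t=0$, at most $d$ observations are attached to each bit, so $h(0)\ge N\Psi(\underline y)-o(N)$. At $t=1$, completing the graphs adds at most $K\delta N+o(N)$ checks on average. Each lowers the entropy by at most one bit.

The entropy of the uncoupled ensemble is therefore at least $N(-U(\underline x)-K\delta)-o(N)$. Letting $\delta\to0$ and $U(\underline x)\to\mathcal E$ proves (c). ∎
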